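\documentclass[10pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath,enumitem}
\usepackage[margin=3.2cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\Gb}{\overline{\Gamma}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\Cr}{C^*_r}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Comp}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\RK}{\mathrm{RK}}
\newcommand{\Ktop}{\mathrm{K}^{\mathrm{top}}}
\newcommand{\EG}{\mathcal{E}\Gamma}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
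\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{K-homological finiteness and relative hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which groups have K-homology that is finitely summable over the group
algebra. For a relatively hyperbolic group $\G$, with arbitrary peripheral
subgroups, we prove a local-to-global principle: a class in the K-theory of the
classifying space comes from a finitely summable Fredholm module over $\Cr\G$ if
and only if its peripheral restrictions do. We also show that commuting
subgroups obstruct summability. It follows that a lattice in a simple Lie group
is K-homologically finite exactly when the real rank is one, and that
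finiteness detects relative hyperbolicity among virtually compact special groups.
\end{abstract}

\maketitle

\section*{Introduction}
K-homology classes of a C*-algebra are abstract elliptic operators. Finite
summability, the requirement that commutators with a dense subalgebra lie in a
Schatten ideal $\LL^p$, is the abstract substitute for finite dimensionality of
the underlying space. It is the hypothesis under which Connes' character formula
computes the index pairing \cite[Ch.~IV]{Con}. A reduced group C*-algebra $\Cr\G$
has a preferred dense subalgebra, namely $\C\G$. Summability over $\C\G$ is
therefore a property of the group, and one would like to know what geometry it
reflects.

Two extremes are understood. Emerson and Nica \cite{EN} built finitely summable
modules from the boundary of a hyperbolic group. They deduced that a single
Schatten exponent serves for the whole K-homology of $\Cr\G$ when $\G$ is, for
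example, a torsion-free cocompact lattice in $\SO(n,1)$ or $\SU(n,1)$. Puschnigg
\cite{Pus} showed that for a higher rank lattice no non-zero class is finitely
summable. Most groups of geometric interest lie in between, since they contain
flats as well as negatively curved directions. The non-uniform lattices of rank
one are the first examples. This article is about the intermediate range.

Let $\RK^*(\G)$ be the equivariant representable K-theory of the classifying
space $\EG$ for proper actions. If $\G$ has a finite classifying space $B\G$, this
is just $\K^*(B\G)$. Kasparov's inflation map
\[
\alpha\colon \K^*(\Cr\G)\longrightarrow \RK^*(\G)
\]
records the topological content of a K-homology class. When $\G$ has a
$\gamma$-element, $\alpha$ identifies the $\gamma$-part of $\K^*(\Cr\G)$ with
$\RK^*(\G)$. When $\G$ is a-T-menable, $\alpha$ is an isomorphism
(\cite{HK,Kas}; see also \cite{EN}). We call $\xi\in\RK^*(\G)$
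\emph{$p$-summable} if it is the inflation of a Fredholm module over $\Cr\G$ which
is $p$-summable over $\C\G$. We call $\G$ \emph{K-homologically finite} if, for
some $p$, every class in $\RK^*(\G)$ is $p$-summable. For an a-T-menable group,
this says precisely that $\Cr\G$ has uniformly summable K-homology over $\C\G$ in
the sense of \cite{EN}.

\begin{thma}
Let $\G$ be a finitely generated group, hyperbolic relative to subgroups
$P_1,\dots,P_k$. For every sufficiently large $p$, a class in $\RK^*(\G)$ is
$p$-summable if and only if its restriction to each $P_i$ is $p$-summable. In
particular, $\G$ is K-homologically finite whenever all the $P_i$ are.
\end{thma}

Nothing is assumed about the peripheral subgroups. They may have torsion, fail
to be finitely presented, or fail to be exact, and $\G$ is not required to have a
$\gamma$-element. Combining Theorem A with obstructions to summability, we obtain
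complete answers for two large families of groups.

\begin{thmb}
A lattice in a connected, non-compact simple Lie group with finite centre is
K-homologically finite if and only if the real rank is one. If $\G$ is any lattice
in $\SO(n,1)$, respectively $\SU(n,1)$, then the K-homology of $\Cr\G$ is uniformly
$p$-summable over $\C\G$ for every $p>n-1$, respectively every $p>2n$.
\end{thmb}

\begin{thmc}
For a virtually compact special group $\G$, the following are equivalent:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=25pt]
\item for every finite-index subgroup $\Lambda\leq\G$, the K-homology of
$\Cr\Lambda$ is uniformly summable over $\C\Lambda$;
\item $\G$ does not contain $F_2\times\Z$;
\item $\G$ is hyperbolic relative to virtually abelian subgroups.
\end{enumerate}
\end{thmc}

The higher rank half of Theorem B is Puschnigg's theorem, and the equivalence of
(b) and (c) in Theorem C is due to Genevois \cite{Gen}. We also prove that mapping
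class groups of genus at least $3$, and the groups $\mathrm{Out}(F_n)$ for
$n\geq5$, have no non-zero finitely summable classes at all.

One limitation should be stated at the outset. We do not decide whether $\alpha$
is injective, a question raised in \cite{EN} for hyperbolic groups. Outside the
a-T-menable case, our existence results therefore describe $\K^*(\Cr\G)$ only
modulo the kernel of $\alpha$.

\smallskip
\noindent\textbf{Other results.} Cabrera and Puschnigg \cite{CP} proved that the
reduced $\gamma$-element of every hyperbolic group is finitely summable. Deeley,
Goffeng and Lorenzo \cite{DGL} recently obtained finitely summable unbounded cycles
for all K-homology classes of finitely generated nilpotent groups. They ask about
bounded cycles in situations where finitely summable unbounded ones cannot exist,
and Theorem A supplies many.

Several ideas below come from elsewhere. The use of boundary functions and right
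translations to make summable modules is from \cite{EN}. The use of contractible
compactifications follows Emerson and Meyer \cite{EM1,EM2}. The model for our
gluing construction is the Julg--Valette module of a tree \cite{JV}. The spectral
gap argument for commuting subgroups is in the tradition of \cite{Sha,BFGM,Pus}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Outline}
Throughout, $1\leq p<\infty$, and summability is over the group algebra. Our first
source of Fredholm modules is a compactification with enough functions of
summable gradient.

\begin{defn}\label{def:comp}
Let $X$ be a proper, locally compact $\G$-space with a base point $o$. Let $\Xb$
be a compact metrizable $\G$-space containing $X$ as an invariant open subset.
\begin{itemize}[leftmargin=20pt,itemsep=3pt]
\item $\Xb$ is \emph{small} if $f(gx)-f(gx')\to0$ as $g\to\infty$, for every
$f\in C(\Xb)$, uniformly for $x,x'$ in compact subsets of $X$.
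\item $\Xb$ is \emph{finitely contractible} if it is $F$-equivariantly
contractible for every finite subgroup $F\leq\G$.
\item A function $f\in C(\Xb)$ is \emph{$p$-Dirichlet} if $g\mapsto f(go)-f(gho)$
belongs to $\ell^p\G$ for every $h\in\G$.
\end{itemize}
\end{defn}

The $p$-Dirichlet functions form a $\G$-invariant $*$-algebra, which is stable
under composition with Lipschitz functions.

\begin{thm}[K-cycles from compactifications]\label{thm:comp}
Assume that $\Xb$ is small and finitely contractible, and that the $p$-Dirichlet
functions are dense in $C(\Xb)$. Then every class in the image of
$\K_*(C_0(X)\rtimes\G)\to\RK^*_\G(X)$ is the pull-back to $X$ of a $p$-summable
class in $\RK^*(\G)$.
\end{thm}

Now let $\G$ be hyperbolic relative to $P_1,\dots,P_k$. Finite peripheral
subgroups can be discarded without affecting any statement, so we take the $P_i$
to be infinite. Let $\Gb=\G\cup Z$ be the compactification by the Bowditch
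boundary $Z$. We call $p$ \emph{admissible} if the $p$-Dirichlet functions are
dense in $C(\Gb)$. All large $p$ are admissible (Lemma~\ref{lem:dirichlet}).

Applied to the cusped space of $\G$, Theorem~\ref{thm:comp} yields every class
that vanishes on the peripheral subgroups. It cannot yield more, since the
Bowditch boundary collapses each $P_i$ to a point. The remaining classes require a
second construction, which is the core of the article.

\begin{thm}[Extension of peripheral K-cycles]\label{thm:ext}
Let $p$ be admissible, and let $x_i\in\K^*(\Cr P_i)$ be $p$-summable classes.
Assume that some $\xi\in\RK^*(\G)$ restricts to $\alpha(x_i)$ on $P_i$ for every
$i$. Then there is a $p$-summable class in $\K^*(\Cr\G)$ which restricts to $x_i$
on $P_i$ for every $i$.
\end{thm}

The construction places a copy of the module $x_i$ on each coset of $P_i$, centred
where the coset is seen from the identity. The direct sum of these copies has
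summable commutators. It is usually not Fredholm, because each of the infinitely
many cosets contributes an index. The total defect is a class in the K-theory of
$C(\Gb)\rtimes_r\G$. A formula of Poincar\'e--Hopf type
(Proposition~\ref{prop:PH}) shows that the defect can be cancelled against copies
of $\ell^2\G$ as soon as $\xi$ exists. The two constructions together give
Theorem~A in the following form.

\begin{thm}[Local-to-global principle]\label{thm:main}
Let $p$ be admissible. A class $\xi\in\RK^*(\G)$ is $p$-summable if and only if its
restriction to each $P_i$ is $p$-summable.
\end{thm}

\begin{cor}\label{cor:amen}
If the $P_i$ are virtually nilpotent, then $\G$ is K-homologically finite. If the
$P_i$ are amenable, then $1\in\RK^0(\G)$ is finitely summable; in particular,
$\Cr\G$ has a finitely summable Fredholm module of index one.
\end{cor}

In the opposite direction, we have the following obstruction.

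\begin{thm}[Commuting subgroups]\label{thm:obs}
Let $\G$ be a countable group, and let $x\in\K^*(\Cr\G)$ be finitely summable.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=25pt,itemsep=3pt]
\item If $x$ is odd, then $x$ restricts to zero on every subgroup with
non-amenable centralizer.
\item Suppose that $\G$ is generated by non-amenable subgroups
$\Lambda_1,\dots,\Lambda_m$, where $m\geq2$. Join $i$ and $j$ when $\Lambda_i$ and
$\Lambda_j$ commute. If the resulting graph is connected, then $x=0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:rigid}
Let $P$ be a product of two non-amenable groups, the mapping class group of a
closed orientable surface of genus at least $3$, or one of $\mathrm{Aut}(F_n)$,
$\mathrm{Out}(F_n)$ with $n\geq5$. Then no non-zero class in $\K^*(\Cr P)$ is
finitely summable. If a finitely generated group $\G$ is hyperbolic relative to
such groups, then a class in $\RK^*(\G)$ is finitely summable exactly when it
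vanishes on the peripheral subgroups.
\end{cor}

\noindent\textbf{Further problems.} The following questions are left open.
\begin{itemize}[leftmargin=20pt,itemsep=3pt]
\item Is $\alpha$ injective for a non-uniform lattice in $\Sp(n,1)$?
\item Which amenable groups of exponential growth are K-homologically finite?
\item Does the equivalence of (a) and (c) in Theorem C hold for residually finite
CAT(0) groups?
\end{itemize}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries on K-homology}
Groups are countable, Hilbert spaces are separable, and tensor products of
C*-algebras are minimal.

\subsection{Fredholm modules and dual algebras}
A unitary representation is \emph{tempered} if it is weakly contained in the
regular representation. Temperedness is preserved by restriction and by
induction. A \emph{Fredholm module} over $\Cr\G$ is a pair $(\pi,T)$, where $\pi$
is a tempered representation on $H$ and $T\in\B(H)$. Modulo compact operators, $T$
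must commute with $\pi(\G)$, and it must be a unitary (even case) or a projection
(odd case). The module is \emph{$p$-summable} if these relations hold modulo
$\LL^p(H)$.

An even module with two different representations $\pi_\pm$ is brought to this
form by adding the degenerate module on $(\pi_+\oplus\pi_-)^{\oplus\infty}$. This
changes neither its class nor its summability. We may likewise assume that $H$ is
infinite-dimensional. The classes having a $p$-summable representative form a
subgroup of $\K^*(\Cr\G)$.

Let $\D_p(\pi)$ be the norm closure of the $*$-algebra
\[
\D_p^\circ(\pi)=\{T\in\B(H):\ [T,\pi(g)]\in\LL^p(H)\text{ for all }g\in\G\}.
\]
It contains $\Comp=\Comp(H)$. Unitaries and projections in matrices over
$\D_p(\pi)/\Comp$ lift to Fredholm modules, so there is a homomorphism
$\K_{*+1}(\D_p(\pi)/\Comp)\to\K^*(\Cr\G)$.

\begin{lem}\label{lem:dual}
Every class in the image of this homomorphism is $p$-summable.
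\end{lem}

\begin{proof}
Replacing $\pi$ by a multiple, we may ignore matrices. The algebra
$\D_p^\circ(\pi)$ is stable under holomorphic calculus, because
\[
[(T-\zeta)^{-1},\pi(g)]=-(T-\zeta)^{-1}[T,\pi(g)](T-\zeta)^{-1}.
\]
Given a projection in the quotient, take a self-adjoint $T\in\D^\circ_p(\pi)$ whose
image is close to it. Some $t$ near $1/2$ lies outside the spectrum of $T$. The
spectral projection of $T$ for $(t,\infty)$ belongs to $\D^\circ_p(\pi)$, and it
represents the same class.

Given a unitary in the quotient, take $T\in\D^\circ_p(\pi)$ whose image is close to
it. Then $T$ is Fredholm, so $0$ is not an accumulation point of the spectrum of
$T^*T$. The partial isometry in the polar decomposition of $T$ therefore belongs to
$\D^\circ_p(\pi)$. It has finite-dimensional kernel and cokernel, and it represents
the same class.
\end{proof}

\subsection{Crossed products as equivariant fields}
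Let $W$ be a locally compact $\G$-space. Each $w\in W$ gives a representation
$T\mapsto T_w$ of $C_0(W)\rtimes_r\G$ on $\ell^2\G$. A function $f$ acts as
multiplication by $g\mapsto f(g^{-1}w)$, and the unitary $u_h$ acts as the right
translation $(\rho_h\psi)(g)=\psi(gh)$. Together these representations are
faithful. We keep the same notation after tensoring with $\B(H)$, and for
multipliers. If $\lambda$ denotes left translation, then
\begin{equation}\label{eq:equiv}
T_{gw}=\lambda_g\,T_w\,\lambda_g^{-1}.
\end{equation}
For compact $W$, the elements of $\Cr\G\subseteq C(W)\rtimes_r\G$ give constant
fields, and these commute with $\lambda$.

\subsection{Representable K-theory}
For a proper, second countable, locally compact $\G$-space $X$, put
$\RK^*_\G(X)=\mathrm{RKK}^\G_*(X;\C,\C)$. Its cycles are equivariant fields of
Hilbert spaces carrying fields of Fredholm operators. We write
$\RK^*(\G)=\RK^*_\G(\EG)$, and $\xi|X$ for the pull-back of $\xi\in\RK^*(\G)$ along
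the classifying map of $X$. If $x$ is the class of $(\pi,T)$, then $\alpha(x)|X$ is
represented by the constant field $T$. Inflation commutes with restriction to
subgroups, and $\RK^*_\G(\G\times_PX)=\RK^*_P(X)$.

\begin{fact}[\cite{EM3}]\label{fact:RK}
\leavevmode
\begin{enumerate}[label=(\roman*),leftmargin=25pt,itemsep=3pt]
\item There is a natural map $\K_*(C_0(X)\rtimes\G)\to\RK^*_\G(X)$, which is
bijective when $X$ is cocompact. It has the following description. Let $T$ be a
multiplier of $J=(C_0(X)\rtimes\G)\otimes\Comp(H)$ which is a unitary or a
projection modulo $J$. Then $\partial[T]\in\K_*(J)$ is sent to the class of the
field $(T_x)_{x\in X}$.
\item If $X'\subseteq X$ is closed and invariant, and $X\setminus X'$ has cocompact
closure, then the following sequence is exact:
\[
\K_*(C_0(X\setminus X')\rtimes\G)\longrightarrow\RK^*_\G(X)
\longrightarrow\RK^*_\G(X').
\]
\end{enumerate}
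\end{fact}

We normalise the signs of the boundary maps so that (i) holds.

\subsection{The assembly map}
We use three standard properties of the Baum--Connes assembly map
$\Ktop_*(\G;D)\to\K_*(D\rtimes_r\G)$. The functor $\Ktop_*(\G;\cdot)$ is Morita
invariant and has six-term exact sequences \cite{CE}. Assembly is bijective for
$D=C_0(X)$ with $X$ proper \cite{GHT}. An equivariant homomorphism which is a
$\KK^F$-equivalence for all finite $F\leq\G$ induces an isomorphism on $\Ktop_*$
\cite{MN}. The last property, applied to $\C\to C(W)$, gives the following.

\begin{fact}\label{fact:contr}
If $W$ is a finitely contractible, compact metrizable $\G$-space, then the image of
the assembly map in $\K_*(C(W)\rtimes_r\G)$ is contained in the image of
$\K_*(\Cr\G)$.
\end{fact}

Finally, we fix an infinite-dimensional Hilbert space $H_0$. The Eilenberg swindle
shows that $\K_*(A\otimes\B(H_0))=0$ for every C*-algebra $A$.

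%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{K-cycles from compactifications}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
Put $A=\Cr\G$ and $N=C(\Xb)\rtimes_r\G$. Inside $N\otimes\B(H_0)$, consider the
C*-algebra and the ideal
\[
\mathfrak{B}=A\otimes\B(H_0)+N\otimes\Comp(H_0),\qquad
J=(C_0(X)\rtimes\G)\otimes\Comp(H_0).
\]
We claim that the map $\K_*(J)\to\K_*(\mathfrak{B})$ is zero. Since $X$ is proper,
every class in $\K_*(J)$ is in the image of assembly. By Fact~\ref{fact:contr}, its
image in $\K_*(N\otimes\Comp(H_0))$ comes from $\K_*(A\otimes\Comp(H_0))$. The
inclusion of $A\otimes\Comp(H_0)$ in $\mathfrak{B}$ factors through
$A\otimes\B(H_0)$, whose K-theory vanishes. This proves the claim. Hence
\[
\partial\colon\K_{*+1}(\mathfrak{B}/J)\longrightarrow\K_*(J)
\]
is surjective.

Next we evaluate at the base point. If $T\in A\otimes\B(H_0)$, then $T_o$ commutes
with $\lambda$. Let $T=fu_g\otimes k$, with $f$ a $p$-Dirichlet function and $k$ of
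finite rank. By \eqref{eq:equiv},
\[
[\lambda_h,T_o]=(T_{ho}-T_o)\lambda_h\in\LL^p.
\]
These two kinds of elements span a dense subspace of $\mathfrak{B}$. So
$T\mapsto T_o$ maps $\mathfrak{B}$ into $\D_p(\lambda\otimes1)$, and it maps $J$
into the compact operators. By Lemma~\ref{lem:dual}, each
$z\in\K_{*+1}(\mathfrak{B}/J)$ determines a $p$-summable class
$x\in\K^*(\Cr\G)$.

It remains to compute $\alpha(x)|X$. By additivity, we may assume that $z$ is
represented by a matrix $T$ over $\mathfrak{B}$ which is a unitary or a projection
modulo $J$. Then $\alpha(x)|X$ is the class of the constant field $T_o$. As $\Xb$
is small, $y\mapsto T_y-T_o$ is a norm-continuous field of compact operators on
$X$. Thus $\alpha(x)|X$ is also the class of the field $(T_y)_{y\in X}$. By
Fact~\ref{fact:RK}(i), this is the image of $\partial z$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries on cusped spaces}
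In this section and the next two, $\G$ is finitely generated and hyperbolic
relative to infinite subgroups $P_1,\dots,P_k$. These are then finitely generated.
We fix a finite symmetric generating set $S$ containing generators for each $P_i$,
and we write $o$ for the identity element.

\subsection{The cusped graph}
Let $V=\bigsqcup_i\G/P_i$, and let $v_i\in V$ be the coset $P_i$. The
\emph{cusped graph} $Y$ of Groves and Manning \cite{GM} is the Cayley graph with a
\emph{horoball} attached along each $v\in V$. The horoball has vertices $(g,v,n)$,
where $g\in v$ and the \emph{depth} $n$ is a non-negative integer, and $(g,v,0)$ is
identified with $g$. Vertical edges join $(g,v,n)$ to $(g,v,n+1)$. Horizontal edges
join $(g,v,n)$ to $(g',v,n)$ when $g$ and $g'$ are at distance at most $2^n$ in the
peripheral word metric.

The graph $Y$ is locally finite and Gromov hyperbolic, and $\G$ acts properly on
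it. Its boundary is the Bowditch boundary $Z$. We identify $Y$ with its vertex set,
and put $\Yb=Y\cup Z$. Thus $\Gb=\G\cup Z$ is a closed subset of $\Yb$.

\begin{fact}[\cite{Bow,GM}]\label{fact:cusp}
The horoball over $v$ has a single accumulation point in $Z$, also denoted $v$, and
distinct cosets give distinct points. The stabilizer $P_v$ acts properly on
$\Yb\setminus\{v\}$. For each $n$, it acts cocompactly on what remains of this set
after deleting the vertices of depth greater than $n$ over $v$.
\end{fact}

In particular, $P_i$ acts properly and cocompactly on
\[
\Omega_i=\Gb\setminus\{v_i\}.
\]
We also record that
\begin{equation}\label{eq:c0}
\big(g\mapsto f(go)-f(gv_i)\big)\in c_0(\G)\qquad\text{for all }f\in C(\Gb).
\end{equation}
Indeed, the vertical ray from $o$ to $v_i$ is a geodesic. If its translate by $g$
meets the ball of radius $r$ about $o$, it does so at depth at most $r$, and so
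$go$ lies within $2r$ of $o$. Thus the translated rays leave every ball, and the
Gromov product $(go|gv_i)_o$ tends to infinity.

\subsection{The Rips complex}
Let $X$ be the Rips complex of $Y$ with parameter $d$, that is, the space of
probability measures on $Y$ whose supports have diameter at most $d$. It is a
locally finite complex. Compactify it as $\Xb=X\cup Z$, where a sequence of
measures converges to $z\in Z$ if their supports do. This is a small
compactification. The next lemma adapts arguments known for hyperbolic groups
\cite{BM,MS}.

\begin{lem}\label{lem:rips}
If $d$ is large enough, then $X$ and $\Xb$ are $F$-equivariantly contractible for
every finite subgroup $F$. In particular, $X$ is a model for $\EG$.
\end{lem}

\begin{proof}
Here $O(1)$ denotes quantities bounded in terms of the hyperbolicity constant of
$Y$ alone. The group $F$ has an orbit of diameter $O(1)$ in $Y$
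\cite[III.$\Gamma$.3.3]{BH}. We measure lengths $|y|$ and Gromov products from a
vertex of this orbit. Let $L$ be a large integer, and let $d\geq4L$.

For each $n\geq L$ we construct a continuous $F$-equivariant map $m_n$ from $\Yb$
to the probability measures on a finite subset of $Y$. It will satisfy
$m_n(y)=\delta_y$ for $|y|\leq n-O(1)$, and each $u$ in the support of $m_n(y)$ will
be of one of two types:
\begin{itemize}[leftmargin=20pt,itemsep=3pt]
\item \emph{fixed}: $u=y$ and $|y|\leq n+O(1)$;
\item \emph{moved}: $|y|\geq n-O(1)$, $\ |u|=n-L+O(1)$, and $(u|y)\geq n-L-O(1)$.
\end{itemize}
Put $m_n(y)=\delta_y$ for $|y|\leq n$. For any other $y\in\Yb$, the vertex $u$ at
distance $n-L$ along a geodesic to $y$ satisfies the second condition, for $y$ and
for all points near $y$. A finite partition of unity now defines $m_n$ on the
compact open set $\{|y|>n\}$. Averaging over $F$ makes $m_n$ equivariant, and only
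changes the constants $O(1)$.

Let $y,y'\in Y$ be at distance at most $d$. Let $u$ lie in the support of $m_n(y)$
or of $m_{n+1}(y)$, and let $u'$ be related to $y'$ in the same way. We check that
$d_Y(u,u')\leq d$. This is clear if both are fixed. Suppose that $u$ is moved, and
put $t=n-L$. By hyperbolicity,
\[
(u|u')\geq\min\{t,(y|y')\}-O(1).
\]
If $u'=y'$ is fixed, then
\[
d_Y(u,u')\leq\max\{|y'|-t,\ t-|y|+d\}+O(1)\leq\max\{L,\ d-L\}+O(1).
\]
If $u'$ is moved, then
\[
d_Y(u,u')\leq\max\{0,\ 2t-|y|-|y'|+d\}+O(1)\leq\max\{0,\ d-2L\}+O(1).
\]
Both bounds are at most $d$ when $L$ is large. For $y=y'\in Z$ we similarly get
$d_Y(u,u')=O(1)$.

Define $r_n(x)=\sum_yx(y)m_n(y)$ for $x\in X$, and $r_n(z)=m_n(z)$ for $z\in Z$. By
the above, $r_n\colon\Xb\to X$ is a continuous $F$-map, and the linear homotopy from
$r_n$ to $r_{n+1}$ stays in $X$. Concatenate these homotopies over $[L,\infty)$, and
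put the identity at time $\infty$. The result is continuous. Indeed, $r_n$ is
eventually the identity on each compact subset of $X$, and moved vertices satisfy
$(u|y)\to\infty$ as $n\to\infty$. The homotopy preserves $X$.

Finally, the image of $r_L$ is supported within $L+O(1)$ of the chosen orbit. It
therefore lies in an $F$-invariant simplex, which contracts to its barycentre.
\end{proof}

We fix such a $d$. Extend the depth function affinely to $X$, and let
$B\subseteq X$ be the open set where the depth exceeds $d+1$. A point of depth at
least $d+1$ is supported in a single horoball. So $B=\bigsqcup_vB_v$, and the
closures of the $B_v$ in $X$ form a disjoint, locally finite family. The set
$X_0=X\setminus B$ is $\G$-cocompact. By Fact~\ref{fact:cusp}, the space
\[
U_v=\Xb\setminus(B_v\cup\{v\})
\]
is proper and cocompact under $P_v$.

\subsection{Dirichlet functions}
The following is essentially Gerasimov's construction of the Floyd map \cite{Ger}.
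We include the short proof. Visual metrics on $Z$ would not suffice here, because
the orbit growth of $\G$ in $Y$ can be superexponential.

\begin{lem}\label{lem:dirichlet}
Every sufficiently large $p$ is admissible.
\end{lem}

\begin{proof}
Any two distinct points of $\Gb$ are joined by a geodesic which meets $\G$, since a
horoball has only one point at infinity. After translation, the geodesic passes
through $o$. Hence there is a closed symmetric neighbourhood $\mathfrak{u}$ of the
diagonal in $\Gb\times\Gb$ such that $\bigcap_gg\mathfrak{u}$ is the diagonal.

Choose a neighbourhood $\mathfrak{u}'$ of the diagonal with
$\mathfrak{u}'\circ\mathfrak{u}'\circ\mathfrak{u}'\subseteq\mathfrak{u}$. By
compactness, $\bigcap_{|g|\leq m}g\mathfrak{u}\subseteq\mathfrak{u}'$ for some
$m\geq1$, where $|g|$ now denotes word length. Put $\mathfrak{u}_0=\Gb\times\Gb$,
and $\mathfrak{u}_n=\bigcap_{|g|\leq mn}g\mathfrak{u}$ for $n\geq1$. Then
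$\mathfrak{u}_{n+1}\circ\mathfrak{u}_{n+1}\circ\mathfrak{u}_{n+1}
\subseteq\mathfrak{u}_n$. Frink's lemma \cite[Ch.~6, Lemma~12]{Kel} provides a
pseudometric $D$ with
\[
\mathfrak{u}_n\subseteq\{D<2^{-n}\}\subseteq\mathfrak{u}_{n-1}.
\]
It is continuous and separates points, so it metrizes $\Gb$.

There is an $r$ such that $(g,gs)\in\mathfrak{u}$ whenever $|g|>r$ and $s\in S$.
Therefore $(g,gs)\in\mathfrak{u}_n$ whenever $|g|>r+mn$, which gives
$D(g,gs)\leq C\,2^{-|g|/m}$. It follows that the $D$-Lipschitz functions, which are
dense, are $p$-Dirichlet for $p>m\log_2|S|$.
\end{proof}

The Dirichlet condition only depends on the restriction of a function to $\Gb$. By
Tietze's theorem, the $p$-Dirichlet functions are thus dense in $C(\Xb)$ for every
admissible $p$.

\begin{lem}\label{lem:cutoff}
If $p$ is admissible, then there is a $p$-Dirichlet function $c_i\geq0$ on $\Gb$,
compactly supported in $\Omega_i$, such that
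$\sum_{h\in P_i}c_i(h^{-1}y)^2=1$ for all $y\in\Omega_i$.
\end{lem}

\begin{proof}
By density and truncation, there is a $p$-Dirichlet function $b\geq0$, compactly
supported in $\Omega_i$, which is positive somewhere on each $P_i$-orbit. Put
$c_i=b\,\big(\sum_h(h.b)^2\big)^{-1/2}$. On the support of $b$ the sum has finitely
many non-zero terms, and it is bounded below. So $c_i$ is the product of $b$ and a
Lipschitz function of a Dirichlet function.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Poincar\'e--Hopf formula}
From now on, $A=\Cr\G$ and $N=C(\Gb)\rtimes_r\G$. The algebra $N$ contains the ideal
$N_0=C_0(\G)\rtimes\G$, as well as the subalgebras $C_0(\Omega_i)\rtimes P_i$. The
latter inclusions induce maps
\[
\theta_i\colon\RK^*_{P_i}(\Omega_i)\cong\K_*(C_0(\Omega_i)\rtimes P_i)
\longrightarrow\K_*(N).
\]
The next statement says that the contributions of the cusps to a globally defined
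class add up to an interior term.

\begin{prop}\label{prop:PH}
Let $\xi\in\RK^*(\G)$, and let $\xi_i$ be its restriction to $P_i$. Then
$\sum_i\theta_i(\xi_i|\Omega_i)$ lies in the sum of the images of $\K_*(A)$ and
$\K_*(N_0)$ in $\K_*(N)$.
\end{prop}

\begin{proof}
Let $V_+=V\sqcup\{*\}$, with $\G$ fixing the extra point. Let $\mathcal{Q}$ be the
closed linear span in $C(\Xb)\otimes\Comp(\ell^2V_+)$ of the subspaces
\[
C_0(X)\otimes e_{**},\quad C_0(\Xb\setminus\{v\})\otimes e_{vv},\quad
C_0(B_v)\otimes e_{*v},\quad C_0(B_v)\otimes e_{v*}\qquad(v\in V).
\]
As the $B_v$ are disjoint, $\mathcal{Q}$ is an invariant C*-subalgebra. Put
$U=\bigsqcup_vU_v$, a proper cocompact $\G$-space. There is an equivariant
extension
\begin{equation}\label{eq:Q}
0\longrightarrow M_2(C_0(B))\longrightarrow\mathcal{Q}\longrightarrow
C_0(X_0)\oplus C_0(U)\longrightarrow0.
\end{equation}
Both $X_0$ and $U$ are proper and cocompact, so we may regard
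$(-\xi|X_0,\ \xi|U)$ as a class in $\Ktop_*$ of the quotient.

We compute its boundary. Let $\overline B$ be the closure of $B$ in $X$, and let
$\Sigma=\overline B\setminus B$. The two diagonal parts of \eqref{eq:Q} are the
extensions associated to the open inclusions of $B$ in $X$ and in
$\bigsqcup_v(\Xb\setminus\{v\})$. In both spaces the closure of $B$ is a copy of
$\overline B$, since $B_v$ accumulates in $Z$ only at $v$. Both extensions
therefore map to
\[
0\longrightarrow C_0(B)\longrightarrow C_0(\overline B)\longrightarrow
C_0(\Sigma)\longrightarrow0,
\]
by maps which are the identity on the ideal. The classes $\xi|X_0$ and $\xi|U$ both
restrict to $\xi|\Sigma$, so they have the same boundary in
$\Ktop_{*+1}(\G;C_0(B))$. The two corner embeddings of $C_0(B)$ in $M_2(C_0(B))$ are
equivariantly homotopic. Hence the boundary of $(-\xi|X_0,\ \xi|U)$ vanishes, and
this class lifts to some $\eta\in\Ktop_*(\G;\mathcal{Q})$.

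Now follow $\eta$ through the equivariant homomorphisms
\[
\mathcal{Q}\longrightarrow C(\Xb)\otimes\Comp(\ell^2V_+)\longrightarrow
C(\Gb)\otimes\Comp(\ell^2V_+),
\]
and then apply Morita invariance and assembly. We obtain a class
$\beta\in\K_*(N)$. By Lemma~\ref{lem:rips} and Fact~\ref{fact:contr}, $\beta$ lies
in the image of $\K_*(A)$.

On the other hand, $B$ is disjoint from $\Gb$, so the composite homomorphism factors
through the quotient in \eqref{eq:Q}. It sends the summand $C_0(X_0)$ into
$C_0(\G)\otimes e_{**}$, which contributes an element of the image of $\K_*(N_0)$.
It sends $C_0(U)$, by restriction, onto
$\bigoplus_vC_0(\Gb\setminus\{v\})\otimes e_{vv}$. The crossed product of this
algebra has $\bigoplus_iC_0(\Omega_i)\rtimes P_i$ as a full corner, cut out by the
projections $e_{v_iv_i}$. Under the standard isomorphism
\[
\big(C(\Gb)\otimes\Comp(\ell^2V_+)\big)\rtimes_r\G\cong N\otimes\Comp(\ell^2V_+),
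\]
an element $a\in C_0(\Omega_i)\rtimes P_i$ of the corner becomes
$a\otimes e_{v_iv_i}$. So the second summand contributes
$\sum_i\theta_i(\xi_i|\Omega_i)$ to $\beta$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Extension of peripheral K-cycles}
In this section we prove Theorem~\ref{thm:ext}. Represent $x_i$ by a $p$-summable
module on a tempered representation $(\sigma_i,H_i)$ of $P_i$. Put
$\D_i=\D_p(\sigma_i)$, and let $z_i\in\K_{*+1}(\D_i/\Comp)$ be the class of the
operator of this module.

\subsection{Spreading a module over the cosets}
Realize $\Ind H_i$ as the space of functions $\varphi\colon\G\to H_i$ which satisfy
$\varphi(gh)=\sigma_i(h)^{-1}\varphi(g)$ for $h\in P_i$ and are square-summable over
$\G/P_i$. It is the direct sum of the subspaces $H_v$ of functions supported on the
cosets $v\in\G/P_i$. For $y\in\Gb$, define
\[
W_{i,y}\colon\Ind H_i\to\ell^2\G\otimes H_i,\qquad
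(W_{i,y}\varphi)(g)=c_i(g^{-1}y)\,\varphi(g),
\]
with $c_i$ as in Lemma~\ref{lem:cutoff}. This map is isometric on $H_v$ when
$y\neq v$, and zero on $H_v$ when $y=v$. So $W_{i,y}$ is a partial isometry. Its
range projection is $(e_i)_y$, where
\[
e_i=\sum_{h\in P_i}c_i\,(h.c_i)\,u_h\otimes\sigma_i(h)
\ \in\ (C_0(\Omega_i)\rtimes P_i)\otimes\B(H_i).
\]
The sum is finite. Consequently, for $b\in\D_i$ the commutator $[1\otimes b,e_i]$
belongs to $(C_0(\Omega_i)\rtimes P_i)\otimes\Comp(H_i)$.

The operator $W_{i,y}^*(1\otimes b)W_{i,y}$ preserves each $H_v$. If $v=gP_i$ and we
identify $H_v$ with $H_i$ by evaluation at $g$, it acts there as
\begin{equation}\label{eq:avg}
b_{v,y}=\sum_{h\in P_i}c_i\big((gh)^{-1}y\big)^2\ \sigma_i(h)\,b\,\sigma_i(h)^{-1}.
\end{equation}
The weights in \eqref{eq:avg} add up to $1$, unless $y=v$. By properness there is a
finite set $E\subseteq P_i$, independent of $v$ and $y$, such that $h^{-1}h'\in E$
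whenever $h$ and $h'$ both carry non-zero weight. In particular, at most $|E|$
weights are non-zero.

\subsection{Cancelling the defect}
Put $H=H_0\oplus H_1\oplus\dots\oplus H_k$, and
$e=1\oplus e_1\oplus\dots\oplus e_k\in N\otimes\B(H)$. Consider the algebras
\[
J=e\big(N\otimes\Comp(H)\big)e,\qquad J_0=e\big(N_0\otimes\Comp(H)\big)e.
\]
Because of the summand $H_0$, these are full corners. Thus $\K_*(J)=\K_*(N)$ and
$\K_*(J_0)=\K_*(N_0)$. Let
\[
Q=\frac{A\otimes\B(H_0)}{A\otimes\Comp(H_0)}\ \oplus\
\bigoplus_{i=1}^k\D_i/\Comp.
\]
The formula $(a,b_1,\dots,b_k)\mapsto a+\sum_ie_i(1\otimes b_i)e_i$ defines a unital
$*$-homomorphism from $Q$ to $e(N\otimes\B(H))e/J$. Let $\A$ be the pull-back. Its
elements are the pairs $(T,q)$, with $T\in e(N\otimes\B(H))e$ and $q\in Q$, which
agree modulo $J$. We have an extension
\[
0\longrightarrow J\longrightarrow\A\longrightarrow Q\longrightarrow0.
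\]

\begin{lem}\label{lem:lift}
There is a class $z\in\K_{*+1}(\A/J_0)$ whose image in $\K_{*+1}(\D_i/\Comp)$ is
$z_i$ for every $i$.
\end{lem}

\begin{proof}
Consider the boundary map $\partial\colon\K_{*+1}(Q)\to\K_*(N)$. Since
$A\otimes\B(H_0)$ has trivial K-theory, the first summand of $Q$ is mapped onto the
image of $\K_*(A)$.

Let $b\in\D_i$ represent $z_i$. The lift $e_i(1\otimes b)e_i$ lies in
$(C_0(\Omega_i)\rtimes P_i)\otimes\B(H_i)$. Hence $\partial z_i=\theta_i(\eta_i)$,
where $\eta_i\in\RK^*_{P_i}(\Omega_i)$ is the class of the corresponding field of
operators, acting on the ranges of $e_i$ (Fact~\ref{fact:RK}(i)). The isometries
$W_{i,y}|H_{v_i}$ identify this field, $P_i$-equivariantly, with the field
$(b_{v_i,y})_{y\in\Omega_i}$ on $H_i$. By \eqref{eq:avg}, $y\mapsto b_{v_i,y}-b$ is
norm-continuous and compact-valued. Therefore
\[
\eta_i=\alpha(x_i)|\Omega_i=\xi_i|\Omega_i.
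\]

By Proposition~\ref{prop:PH}, we can now choose a class $z_0$ over the first summand
of $Q$ such that $\partial(z_0,z_1,\dots,z_k)$ lies in the image of $\K_*(J_0)$. Then
the boundary of $(z_0,\dots,z_k)$ in $\K_*(J/J_0)$ is zero, so this class lifts to
$\K_{*+1}(\A/J_0)$.
\end{proof}

\subsection{Summability and restriction}
Let $\pi$ be the tempered representation of $\G$ on
\[
\mathbf{H}=(\ell^2\G\otimes H_0)\oplus\bigoplus_{i=1}^k\Ind H_i.
\]
For $y\in\Gb$, put $W_y=1\oplus\bigoplus_iW_{i,y}\colon\mathbf{H}\to\ell^2\G\otimes H$.
As $W_yW_y^*=e_y$, the formula
\[
R_y(T,q)=W_y^*\,T_y\,W_y
\]
defines a $*$-homomorphism $R_y\colon\A\to\B(\mathbf{H})$. We have
\begin{equation}\label{eq:R}
R_{gy}(\cdot)=\pi(g)\,R_y(\cdot)\,\pi(g)^{-1}.
\end{equation}
The homomorphism $R_o$ is unital, and it maps $J_0$ to compact operators. The
homomorphism $R_{v_i}$ vanishes on $J_0$, and it is unital as a map into
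$\B(\mathbf{H}\ominus H_{v_i})$.

\begin{lem}\label{lem:est}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=25pt,itemsep=3pt]
\item $R_o(\A)\subseteq\D_p(\pi)$.
\item Let $(T,q)\in\A$, and let $b\in\D_j$ lift the $j$-th peripheral component of
$q$. Then, on $\mathbf{H}=(\mathbf{H}\ominus H_{v_j})\oplus H_{v_j}$,
\[
R_o(T,q)\equiv R_{v_j}(T,q)\oplus b\qquad\text{modulo compact operators.}
\]
\end{enumerate}
\end{lem}

\begin{proof}
Both assertions may be checked on a set with dense linear span. We use the elements
$(T,q)$, with the evident $q$, for which $T$ is of one of three kinds:
\begin{enumerate}[label=(\arabic*),leftmargin=25pt,itemsep=2pt]
\item $T\in A\otimes\B(H_0)$;
\item $T=e(fu_g\otimes\kappa)e$, with $f$ a $p$-Dirichlet function and $\kappa$ of
finite rank;
\item $T=e_i(1\otimes b)e_i$, with $b\in\D_p^\circ(\sigma_i)$.
\end{enumerate}
We compare $R_o$ with $R_y$. For (i), we take $y\in\G$ and show that the difference
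is in $\LL^p$; this suffices by \eqref{eq:R}. For (ii), we take $y=v_j$. If $f$ is a
$p$-Dirichlet function, put
\[
m_f(g)=f(g^{-1}o)-f(g^{-1}y).
\]
Then $m_f\in\ell^p\G$ when $y\in\G$. By \eqref{eq:c0}, $m_f\in c_0(\G)$ when $y=v_j$.

\emph{Kind} (1). Here $R_y$ does not depend on $y$.

\emph{Kind} (2). Choose a block-diagonal projection $\chi$ of finite rank on $H$ with
$\kappa=\chi\kappa\chi$. Then
\[
R_y(T,0)=\big((1\otimes\chi)W_y\big)^*\,(fu_g\otimes\kappa)_y\,
\big((1\otimes\chi)W_y\big).
\]
Between $o$ and $y$, the middle factor changes by $m_f\rho_g\otimes\kappa$. For the
outer factors, on $\Ind H_i$ we have
\[
(1\otimes\chi)(W_{i,o}-W_{i,y})=(m_{c_i}\otimes\chi)\,\widetilde W,
\]
where $\widetilde W$ restricts a function to the support of $m_{c_i}$. This support
meets each coset in at most $2|E|$ points, so $\widetilde W$ is bounded. Thus all
three factors change by $\LL^p$ operators when $y\in\G$, and by compact operators
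when $y=v_j$.

\emph{Kind} (3). The difference $R_o-R_y$ is the direct sum of the operators
$b_{v,o}-b_{v,y}$, for $v\in\G/P_i$. Put
\[
\epsilon_v=\sum_{g\in v}|m_{c_i^2}(g)|.
\]
This is the $\ell^1$-distance between the two systems of weights in \eqref{eq:avg}.
The sum has at most $2|E|$ non-zero terms. So $(\epsilon_v)$ is in $\ell^p$ when
$y\in\G$, and in $c_0$ when $y=v_j$.

Suppose that $v\neq y$. Both systems of weights add up to $1$, so
$b_{v,o}-b_{v,y}$ is a finite linear combination of differences
\[
\sigma_i(h)\,b\,\sigma_i(h)^{-1}-\sigma_i(h_0)\,b\,\sigma_i(h_0)^{-1},
\]
and it belongs to $\LL^p$. For all but finitely many $v$ we have $\epsilon_v<2$. We
can then choose $h_0$ with non-zero weight in both systems, so that $h_0^{-1}h\in E$
for every $h$ that occurs. This gives
\[
\|b_{v,o}-b_{v,y}\|_p\leq\epsilon_v\,\max_{h\in E}\|[\sigma_i(h),b]\|_p.
\]
Hence the direct sum over $v\neq y$ is in $\LL^p$ when $y\in\G$, and it is compact
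when $y=v_j$. This proves (i).

The only remaining block occurs when $i=j$ and $v=y=v_j$. There $b_{v,y}=0$, while
$b_{v,o}-b$ is compact. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
By Lemma~\ref{lem:est}(i), $R_o$ induces a homomorphism $\A/J_0\to\D_p(\pi)/\Comp$.
By Lemma~\ref{lem:dual}, the class $z$ of Lemma~\ref{lem:lift} determines a
$p$-summable class $x\in\K^*(\Cr\G)$.

The decomposition in Lemma~\ref{lem:est}(ii) is $P_j$-invariant. So the restriction
of $x$ to $P_j$ is the sum of $x_j$ and the class determined by $R_{v_j}$. Now
$R_{v_j}$ is a unital homomorphism defined on $\A/J_0$, and by \eqref{eq:R} its range
commutes with $\pi(P_j)$. It therefore sends unitaries and projections to degenerate
modules. Thus $x$ restricts to $x_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The restriction of a $p$-summable module to a subgroup is $p$-summable. Conversely,
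assume that $\xi$ restricts to $\alpha(x_i)$ on $P_i$, with each $x_i$ a
$p$-summable class. Let $x$ be given by Theorem~\ref{thm:ext}. Then
$\eta=\xi-\alpha(x)$ vanishes on every $P_i$.

The closed set $\overline B\subseteq X$ is a disjoint union of spaces induced from
proper $P_i$-spaces, so $\eta|\overline B=0$. By Fact~\ref{fact:RK}(ii), $\eta|X$ lies
in the image of $\K_*(C_0(X)\rtimes\G)$. The compactification $\Xb$ is small and
finitely contractible, and its $p$-Dirichlet functions are dense.
Theorem~\ref{thm:comp} therefore gives a $p$-summable class $x'$ with
$\alpha(x')|X=\eta|X$. As $X$ is a model for $\EG$, we conclude that
$\xi=\alpha(x+x')$.
\end{proof}

Theorem A follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:dirichlet}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Commuting subgroups}
Let $(\pi,T)$ be a $p$-summable module over $\Cr\G$. We may assume that $p\geq2$,
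and that $T$ is self-adjoint in the odd case. By conjugation, $\G$ acts on the
affine space $T+\LL^p$.

\begin{lem}\label{lem:gap}
Let $\Lambda\leq\G$ be non-amenable. Then $\Lambda$ fixes at most one point of
$T+\LL^p$, and the centralizer of $\Lambda$ fixes at least one. In the odd case, the
latter point can be taken self-adjoint.
\end{lem}

\begin{proof}
By Kesten's theorem, some finitely supported probability measure on $\Lambda$ has
norm less than $1$ in $\Cr\Lambda$. Let $M$ denote averaging over conjugation with
respect to this measure. The action on $\LL^2$ is $\pi\otimes\overline\pi$, which is
tempered, so $\|M\|<1$ on $\LL^2$. As $\|M\|\leq1$ on the compact operators,
interpolation gives $\|M\|<1$ on $\LL^p$.

Hence $M$ has a unique fixed point in $T+\LL^p$, namely $\lim_nM^nT$. Any
$\Lambda$-fixed point equals this one. The centralizer of $\Lambda$ commutes with
$M$, so it fixes this point.
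\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obs}]
(i) By Lemma~\ref{lem:gap}, there is a self-adjoint $T'\in T+\LL^p$ which commutes
with the given subgroup. A spectral projection of $T'$ is then a compact
perturbation of $T$ which commutes with the subgroup. So the restricted class is
zero.

(ii) Every $\Lambda_i$ commutes with some $\Lambda_j$. By Lemma~\ref{lem:gap},
$\Lambda_i$ has exactly one fixed point $T_i\in T+\LL^p$. If $\Lambda_j$ commutes with
$\Lambda_i$, then it fixes $T_i$ by uniqueness, so $T_j=T_i$. By connectedness, all
the $T_i$ equal a single $\G$-invariant operator $T'$.

In the odd case we conclude as in (i). In the even case, the kernel and cokernel of
$T'$ are finite-dimensional tempered representations of a non-amenable group, so
they are zero. The polar decomposition of $T'$ then gives an invariant unitary
representing $x$, and $x=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
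\section{K-homologically finite groups}

\subsection{Virtually nilpotent groups}
For nilpotent groups, finite summability was established in \cite{DGL}, in the
stronger unbounded sense. We need finite extensions as well, together with an
explicit exponent.

\begin{prop}\label{prop:nil}
Let $P$ be a finitely generated, infinite, virtually nilpotent group, with growth
degree $D$. Then every class in $\RK^*(P)$ is $p$-summable for every $p>D$.
\end{prop}

\begin{proof}
Modulo a finite normal subgroup, $P$ is a uniform lattice in $G\rtimes C$, where $G$
is a simply connected nilpotent Lie group and $C$ is a compact group of
automorphisms \cite{Dek}. Then $G$ is a cocompact model for $\mathcal{E}P$.

Identify $G$ with its Lie algebra, and write it as $\bigoplus_jV_j$, where the $V_j$
are $C$-invariant complements in the lower central series. Let $\delta_t$ act as
$t^j$ on $V_j$, and fix a $C$-invariant inner product making the $V_j$ orthogonal.
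For $x\neq0$, define $\|x\|$ by requiring $\delta_{1/\|x\|}x$ to be a unit vector, and
put $\|0\|=0$. The map $x\mapsto\delta_{1/(1+\|x\|)}x$ identifies $G$ with the
interior of the closed unit ball $\overline G$.

By the Baker--Campbell--Hausdorff formula, the $V_j$-component of the vector
$axb-x$ is a polynomial in $x$ of weighted degree less than $j$. So the images of $x$
and $axb$ in the ball are at Euclidean distance $O(1/\|x\|)$, uniformly for $a,b$ in
compact sets. It follows that the action of $G\rtimes C$ extends to $\overline G$, and
that $\overline G$ is a small compactification.

The number of $g\in P$ with $\|go\|\leq t$ is $O(t^D)$, where $D=\sum_jj\dim V_j$ is
the growth degree. Hence Lipschitz functions on the ball are $p$-Dirichlet for
$p>D$. Finally, every finite subgroup of $G\rtimes C$ is conjugate into $C$, which
acts linearly on the ball. So $\overline G$ is finitely contractible. Now apply
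Theorem~\ref{thm:comp} and Fact~\ref{fact:RK}(i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:amen}]
The first statement follows from Theorem A and Proposition~\ref{prop:nil}. If $P_i$
is amenable, then its trivial representation is tempered. It defines a $1$-summable
module with inflation $1$, so Theorem A applies to $1\in\RK^0(\G)$. Restricting to the
trivial subgroup shows that the resulting module has index one.
\end{proof}

\subsection{Lattices}
\begin{proof}[Proof of Theorem B]
In higher rank, every finitely summable class in $\K^*(\Cr\G)$ is zero \cite{Pus}. So
$1\in\RK^0(\G)$ is not finitely summable.

In rank one, normalise the symmetric space $\mathbb{X}$ to have maximal sectional
curvature $-1$, and let $\omega$ be its volume entropy. Thus $\om{}$ equals $n-1$,
$2n$, $4n+2$ or $22$ in the real, complex, quaternionic and octonionic cases. The
lattice $\G$ is hyperbolic relative to its cusp subgroups, if any, with Bowditch
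boundary $\partial\mathbb{X}$ \cite{Bow}. The cusp subgroups are virtually nilpotent,
of growth degree $\omega$.

We check that every $p>\omega$ is admissible. As $\mathbb{X}$ is CAT$(-1)$, the Gromov
product extends continuously to the boundary, and $e^{-(\cdot|\cdot)}$ satisfies the
triangle inequality \cite{NS}. Fix a base point $x_0\in\mathbb{X}$. For
$z\in\partial\mathbb{X}$, the function $f_z(g)=e^{-(gx_0|z)}$ extends continuously to
$\Gb$, and
\[
|f_z(g)-f_z(gh)|\leq C_h\,e^{-d(x_0,gx_0)}.
\]
The Poincar\'e series converges for $p>\omega$, so $f_z$ is $p$-Dirichlet. Together
with the finitely supported functions, the $f_z$ separate the points of $\Gb$. So $p$
is admissible, by the Stone--Weierstrass theorem.

By Theorem~\ref{thm:main} and Proposition~\ref{prop:nil}, every class in $\RK^*(\G)$ is
$p$-summable for every $p>\omega$. Lattices in $\SO(n,1)$ and $\SU(n,1)$ are
a-T-menable, so for them $\alpha$ is an isomorphism.
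\end{proof}

\subsection{Special groups}
\begin{proof}[Proof of Theorem C]
Every finite-index subgroup of $\G$ is again virtually compact special. It is
a-T-menable, so its inflation map is an isomorphism. The equivalence of (b) and (c)
is proved in \cite{Gen}. If (b) holds, then it holds for all finite-index subgroups.
These therefore satisfy (c), and Corollary~\ref{cor:amen} gives (a).

Now suppose that $\G$ contains $F_2\times\langle z\rangle$, with $z$ of infinite order.
Cyclic subgroups of virtually special groups are virtual retracts \cite{Min}. So there
are a finite-index subgroup $\Lambda\ni z$ and a homomorphism $\phi\colon\Lambda\to\Z$
with $\phi(z)=1$. Pull back a generator of $\RK^1(\Z)=\K^1(S^1)$ along $\phi$. This gives
a class in $\RK^1(\Lambda)\cong\K^1(\Cr\Lambda)$ whose restriction to $\langle z\rangle$
is non-zero. But $z$ commutes with the non-amenable group $F_2\cap\Lambda$. By
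Theorem~\ref{thm:obs}(i), the class is not finitely summable, so (a) fails.
\end{proof}

\subsection{Mapping class groups and automorphisms of free groups}
\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
We verify the hypothesis of Theorem~\ref{thm:obs}(ii). For a product it is evident.

The mapping class group of genus $g$ is generated by the Dehn twists about the
Lickorish curves $a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_{g-1}$ \cite{FM}. Here $a_i$ meets
$b_i$ once, $c_i$ meets each of $b_i$ and $b_{i+1}$ once, and all other pairs are
disjoint. Denote the twists by the same letters. The subgroups $\langle a_i,b_i\rangle$
and $\langle b_i,c_i\rangle$ are non-amenable. Those of the first kind commute with one
another. Moreover, $\langle b_i,c_i\rangle$ commutes with $\langle a_j,b_j\rangle$ for
$j\notin\{i,i+1\}$, and such a $j$ exists when $g\geq3$.

By Nielsen's theorem, $\mathrm{Aut}(F_n)$ is generated by the copies of
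$\mathrm{Aut}(F_2)$ attached to the pairs of basis elements. Disjoint pairs give
commuting subgroups, and the graph of disjoint pairs is connected for $n\geq5$. The
images of these subgroups in $\mathrm{Out}(F_n)$ surject onto $\mathrm{GL}_2(\Z)$, so
they are non-amenable.

The last statement of the corollary now follows from Theorem A.
\end{proof}

\end{document}
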